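\documentclass[12pt]{amsart}
\usepackage[left=2.9cm,right=2.9cm,top=3.2cm,bottom=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Str}{Strategy}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

\title[Boundedness of Calabi--Yau manifolds with $b_2=2$]{On boundedness of Calabi--Yau manifolds with second Betti number two}
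\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\ge 3$, we show that a closed $2n$-manifold with $b_2=2$ whose cup form is irreducible over $\Q$ carries only finitely many deformation types of Calabi--Yau structures, and more generally of K\"ahler structures with nef canonical class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It is unknown whether Calabi--Yau manifolds of a given dimension form finitely many families. A more modest hope is that only finitely many families live on one smooth manifold. Wilson \cite{Wil21} posed a numerical version of this problem for threefolds, and it makes sense in every dimension:

\begin{Que}\label{Que}
Fix $n\ge3$, a lattice $\Lambda$, and integral forms $F$ and $P$ on $\Lambda$ of degrees $n$ and $n-2$. Consider the Calabi--Yau $n$-folds $X$ admitting an isomorphism $H^2(X,\Z)/\mathrm{torsion}\simeq\Lambda$ under which
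\[
x^n=F(x),\qquad c_2(X)\cdot x^{n-2}=P(x).
\]
Do they form a bounded family?
\end{Que}

\begin{Rem}
We call $F$ the \emph{cup form}, and say that $X$ has \emph{type} $(F,P)$. Since $p_1=-2c_2$ in rational cohomology, the type depends only on the oriented smooth manifold. The difficulty is that the type does not tell us where the ample cone lies. A priori this cone can be very narrow, and very close to the hypersurface $F=0$.
\end{Rem}

For $b_2=1$ the answer is yes, by Matsusaka's theorem. In fact, Koll\'ar \cite{Kol91} showed that a manifold with $b_2=1$ carries only finitely many deformation types of K\"ahler structures. Without a restriction on $b_2$ this fails, and even the Chern numbers can be unbounded \cite{ST16}. The hyperk\"ahler analogue of Question \ref{Que} was answered by Huybrechts \cite{Huy03}.

For simply connected threefolds, Wilson \cite{Wil21} settled the case $b_2=2$, and recent preprints of Li \cite{Li26a}, \cite{Li26b} treat $b_2\ge3$. These works use that threefold flops preserve smoothness and change $F$ and $P$ by explicit terms of a fixed sign. Neither fact is available for $n\ge4$, where the case $b_2\ge2$ does not seem to have been treated in the literature.

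We answer the question in all dimensions when $b_2=2$ and $F$ is irreducible. A \emph{real root} of $F$ means a zero of $F$ in $\PP(\Lambda_\R)$.

\begin{Thm}\label{Thm main}
Let $n\ge3$, let $\Lambda$ have rank two, and fix $F$ and $P$.

(1) If $F$ is irreducible over $\Q$, then the Calabi--Yau $n$-folds of type $(F,P)$ form a bounded family.

(2) The same holds if every real root of $F$ is irrational and has larger multiplicity in $F$ than in $P$.

(3) For arbitrary $F$, the Calabi--Yau $n$-folds with cup form $F$ that admit a divisorial contraction form a bounded family.
\end{Thm}

For irreducible forms, we can also drop the Calabi--Yau condition in favour of nefness:

\begin{Cor}\label{Cor main}
Let $M$ be a closed oriented smooth manifold of dimension $2n\ge6$ with $b_2(M)=2$, whose cup form is irreducible over $\Q$. Then the compact K\"ahler manifolds diffeomorphic to $M$ and with nef canonical class belong to finitely many deformation types.
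\end{Cor}

\begin{Rem}
Irreducible forms have density one among integral binary forms of degree $n$, and they do occur for Calabi--Yau manifolds. A general hypersurface of degree $2n+1$ in $\PP(1^{n+1},n)$ has a single singular point, of type $\frac1n(1,\dots,1)$. Its crepant resolution has $b_2=2$, and in suitable rational coordinates its cup form is a multiple of $(2n+1)x^n-y^n$. This form is irreducible if, for example, $2n+1$ is squarefree.
\end{Rem}

\begin{Rem}
We do not settle Question \ref{Que} for all binary forms. Our proof shows that in an unbounded sequence of fixed type with $b_2=2$, the ample cones can accumulate only at rational roots of $F$, or at irrational roots where $P/F$ has no pole. We do not exclude these two possibilities, and we do not treat $b_2\ge3$.
\end{Rem}

\begin{Str}
An ample class $H$ with $H^n=1$ defines a Euclidean norm on $\Lambda_\R$, which can be computed from $F$ alone. We distinguish two cases according to the position of $H$.

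If $H$ stays away from the roots of $F$, then $\Lambda$ has a basis of bounded norm. We show that the pseudo-effective cone is never narrow for this norm, so there is a big integral class of bounded volume. Birkar's theorems and the length of extremal rays then produce a nef and big integral class of bounded volume.

If $H$ approaches a root as in Theorem \ref{Thm main}(1), then $c_2\cdot H^{n-2}$ tends to infinity. By Roth's theorem, so does the norm of the shortest nonzero vector of $\Lambda$. We prove that these two quantities cannot both be large. A count of sections on $X\times X$ gives a symmetric differential with a small twist. If its multiplicities are small over the complement of a subset of codimension two, then it bounds $c_2$. If not, its locus of large multiplicity determines an integral divisor class, which we bound by means of a resultant.

Several of these ideas come from elsewhere. The use of the arithmetic of the cup form goes back to Wilson \cite{Wil89}. We select a locus of large multiplicity as in Faltings' product theorem \cite{Fal91} and in \cite{EKL95}. Our volume estimate uses Mumford's induction on hyperplane sections \cite{Mum66}; a related bigness criterion for threefolds is \cite[Lemma 2.2]{Li26a}.
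\end{Str}

\section{Preliminaries}

All varieties are complex and projective, and $n\ge3$. A \emph{Calabi--Yau $n$-fold} is a smooth $n$-fold $X$ with $K_X\equiv0$ whose Ricci-flat K\"ahler metrics have restricted holonomy $SU(n)$. Then $\pi_1(X)$ is finite and $h^{2,0}(X)=0$ \cite{Bea83}. In particular, $H^2(X,\Z)/\mathrm{torsion}$ is the lattice of integral divisor classes in $N^1(X)=H^2(X,\R)$. Since these metrics are not flat, Yau's theorem \cite{Yau78} gives $c_2(X)\cdot H^{n-2}>0$ for ample $H$.

\subsection{The norm defined by an ample class}

For numerical classes we write $x\preceq y$ if $y-x$ is pseudo-effective. A \emph{normalized ample class} is a class $H=L/(L^n)^{1/n}$ with $L$ an ample divisor. Given $H$, put
\[
\deg x=x\cdot H^{n-1},\qquad q(x,y)=x\cdot y\cdot H^{n-2},\qquad |x|_H^2=2(\deg x)^2-q(x,x).
\]
By the Hodge index theorem, $|\cdot|_H$ is a Euclidean norm. Nonzero pseudo-effective classes have positive degree. Effective divisors $D,D'$ without common components satisfy $q(D,D')\ge0$.

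When $\rho(X)=2$, we denote by $\alpha$ a class with $\deg\alpha=0$ and $q(\alpha,\alpha)=-1$. It is unique up to sign, and $H,\alpha$ is an orthonormal basis.

\subsection{Volumes}

We call a class \emph{moving} if it is a positive multiple of the class of a linear system without fixed components.

\begin{Lem}\label{Lem vol}
Let $x$ be a big class on a normal $\Q$-factorial $n$-fold.

(1) If $H$ is ample, then $\vol(x)\le (x\cdot H^{n-1})^n/(H^n)^{n-1}$.

(2) If $y$ is moving, then $y\preceq \dfrac{\vol(x+y)}{\vol(x)}\,x$.
\end{Lem}

\begin{proof}
By Fujita approximation \cite[11.4.4]{Laz04}, on some resolution there is a nef class $\tilde x$, dominated by the pullback of $x$, with $\tilde x^n$ as close to $\vol(x)$ as we wish. Part (1) follows from the Khovanskii--Teissier inequality for $\tilde x$ and $H$.

For (2), we may assume that $y$ is the pushforward of a nef class $\tilde y$ dominated by the pullback of $y$. Then $n\tilde x^{n-1}\cdot\tilde y\le(\tilde x+\tilde y)^n\le\vol(x+y)$. By Siu's criterion \cite[2.2.15]{Laz04}, $s\tilde x-\tilde y$ is big whenever $s\tilde x^n>n\tilde x^{n-1}\cdot\tilde y$. Now push forward.
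\end{proof}

\subsection{Tensors}

A \emph{tensor bundle} on $X$ is a direct summand of $\Omega_X^{\otimes a}\otimes T_X^{\otimes b}$ for some $a,b\ge0$.

\begin{Lem}\label{Lem tensor}
Let $X$ be a Calabi--Yau $n$-fold, $\cT$ a tensor bundle, $N$ a line bundle, and $0\neq s\in H^0(X,\cT\otimes N)$.

(1) $N$ is pseudo-effective.

(2) If $N\equiv0$, then $s(x)$ is nonzero and $SU(n)$-invariant for every $x\in X$.
\end{Lem}

\begin{proof}
If $K_X$ is pseudo-effective, then every torsion-free quotient of $\Omega_X^{\otimes m}$ has pseudo-effective determinant \cite{CPe11}, \cite{CP19}. We have $T_X\simeq\Omega_X^{n-1}\otimes K_X^{-1}$, so $s$ embeds a line bundle of class $-N$ in some $\Omega_X^{\otimes m}$. Taking the quotient by its saturation gives (1).

In (2), $N$ is trivial on the compact universal cover. There $s$ is parallel by the Bochner principle \cite{Bea83}.
\end{proof}

\subsection{Results of Birkar}

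We need three special cases of Birkar's theorems.

\begin{Thm}\label{Thm Birkar}
Fix $n$ and $v>0$. Let $X$ range over $\Q$-factorial $n$-folds with canonical singularities and $K_X\equiv0$.

(1) \cite[Corollary 1.4]{Bir23} There is $m=m(n)$ such that $|mD|$ defines a birational map for every big integral divisor $D$ on $X$.

(2) \cite[Corollary 1.6]{Bir23} Those $X$ that carry a nef and big integral divisor $N$ with $N^n\le v$ form a bounded family. If moreover $N$ is effective, then the pairs $(X,\operatorname{Supp}N)$ form a bounded family.

(3) \cite[Theorem 1.8]{Bir21} There is $\tau=\tau(n,v)>0$ with the following property. If $A$ is very ample on $X$ with $A^n\le v$, and $\Delta$ is an effective $\R$-divisor with $\Delta\preceq A$, then $(X,\tau\Delta)$ is klt.
\end{Thm}

\section{Symmetric differentials and the second Chern class}

Here we show that a large second Chern class forces the existence of a small integral divisor class. The precise statements are Theorem \ref{Thm c2} and Corollary \ref{Cor c2}. We fix a Calabi--Yau $n$-fold $X$, of any Picard number, and a normalized ample class $H$.

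\subsection{A symmetric differential with a small twist}

\begin{Lem}\label{Lem phi}
There are an integer $k>0$ divisible by $4n^2$, a number $t\in(0,5]$, a line bundle $\cL\equiv tkH$, and a nonzero section $\varphi\in H^0(X,\Sym^k\Omega_X\otimes\cL)$.
\end{Lem}

\begin{proof}
Choose a very ample $L$ proportional to $H$, and put $d=L^n$. The bundle $\Omega_X$ is semistable, being Hermite--Einstein. By \cite{Fle84}, after replacing $L$ by a multiple, $\Omega_X$ remains semistable on a general curve $\Gamma$ cut out by $n-1$ members of $|L|$. So every $\Sym^j\Omega_X|_\Gamma$ is semistable of degree zero.

A semistable bundle of slope $s$ on $\Gamma$ has no sections if $s<0$. If $s\ge0$, its $h^0$ is at most $s+1$ times its rank. The conormal bundle of $\Gamma$ is $(L^{-1})^{\oplus(n-1)}$. Filtering by the order of vanishing along $\Gamma$, we get for all $j$
\begin{equation}\label{eq h0}
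\frac{h^0(X,\Sym^j\Omega_X\otimes L^a)}{\rk\Sym^j\Omega_X}\le\sum_{i=0}^a\binom{i+n-2}{n-2}\bigl((a-i)d+1\bigr)=\frac{d\,a^n}{n!}+O(a^{n-1}).
\end{equation}

The space $H^0(X\times X,L^m\boxtimes L^m)$ has dimension $(1+o(1))(dm^n/n!)^2$. Filter it by the order of vanishing along the diagonal. The $j$-th graded piece embeds in $H^0(X,\Sym^j\Omega_X\otimes L^{2m})$. By \eqref{eq h0}, the pieces with $j\le\frac25md^{1/n}$ have total dimension at most
\[
(1+o(1))\left(\tfrac45\right)^n(dm^n/n!)^2.
\]
Hence for $m\gg0$ there is a nonzero piece of order $k>\frac25md^{1/n}$. We take $\cL=L^{2m}\equiv 2md^{1/n}H$. Replacing $\varphi$ by a power makes $k$ divisible by $4n^2$ and does not change $t$.
\end{proof}

Fix $k,t,\cL,\varphi$ as in the lemma, and put $h=k/(4n^2)$. Let $p\colon\PP\to X$ be the bundle of lines in $T_X$, so that $p_*\cO_\PP(k)=\Sym^k\Omega_X$. Then $\varphi$ is a section of $\cO_\PP(k)\otimes p^*\cL$. Let $\Sigma\subset\PP$ be the closed set of points where this section has multiplicity at least $nh$.

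\subsection{Curves on which the cotangent bundle is negative}

\begin{Lem}\label{Lem curve}
The $\Q$-twisted bundle $\Omega_X\langle 2tH\rangle$ is nef on every irreducible curve not contained in $p(\Sigma)$.
\end{Lem}

\begin{proof}
Let $\nu\colon\Gamma\to X$ be a nonconstant map from a smooth curve, and suppose that
\[
\sigma:=-\mu_{\min}(\nu^*\Omega_X)>2t\deg\nu^*H.
\]
We must show that $\nu(\Gamma)\subset p(\Sigma)$. As $\nu^*\Omega_X$ has degree zero, $\mu_{\max}(\nu^*\Omega_X)\le(n-1)\sigma$.

The twist of $\nu^*\Omega_X$ by a class of degree $3\sigma/4$ is not nef. So after a finite cover of $\Gamma$, which rescales all slopes equally, there is a quotient line bundle $Q$ of $\nu^*\Omega_X$ with $-\sigma\le\deg Q\le-3\sigma/4$. It defines a lift $\nu'\colon\Gamma\to\PP$ with $\nu'^*\cO_\PP(1)=Q$. The bundle $\nu'^*\Omega_\PP$ is an extension of a subbundle of $\nu^*\Omega_X\otimes Q^{-1}$ by $\nu^*\Omega_X$. Hence $\mu_{\max}(\nu'^*\Omega_\PP)\le n\sigma$.

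Let $j$ be the multiplicity of $\varphi$ at a general point of $\nu'(\Gamma)$. The jets of order less than $j$ vanish along the whole curve, so the $j$-th jet is a nonzero section of
\[
\Sym^j(\nu'^*\Omega_\PP)\otimes Q^k\otimes\nu^*\cL .
\]
The maximal slope of this bundle is therefore nonnegative:
\[
0\le jn\sigma-\tfrac34k\sigma+\tfrac12k\sigma .
\]
Thus $j\ge k/(4n)=nh$, and $\nu'(\Gamma)\subset\Sigma$.
\end{proof}

\subsection{Divisor classes from resultants}

Let $\Res$ denote the resultant of $n$ forms in $n$ variables. It is $SL_n$-invariant, and its degree in each form is the product of the degrees of the others. We use two further properties; see \cite[Chapters 3, 4 and 13]{GKZ94} for resultants and Chow forms.

\smallskip
(a) Suppose that $f_1,\dots,f_r$ meet properly in $\PP^{n-1}$, where $r\le n-1$. As a polynomial in the linear forms $\ell_1,\dots,\ell_{n-r}$, the resultant $\Res(f_1,\dots,f_r,\ell_1,\dots,\ell_{n-r})$ is the Chow form of the intersection cycle.

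(b) Let $f_1,\dots,f_n$ be forms of degree at least $h$ over $\mathbb C[[u]]$. Suppose that all of them have multiplicity at least $h$ at a closed point $z$ of $\PP^{n-1}_{\mathbb C[[u]]}$. Then $u^{h^n}$ divides $\Res(f_1,\dots,f_n)$.

\smallskip
To see (b), note that general forms with this property meet in a scheme of finite length. The order of their resultant equals this length, which is at least $h^n$. The order can only increase under specialization.

\begin{Lem}\label{Lem G}
If $p(\Sigma)$ has codimension at most one in $X$, then there is an integral class $G\not\equiv0$ with $0\preceq G\preceq 5n(4n^2)^nH$.
\end{Lem}

\begin{proof}
For $\partial\in\Sym^jT_X$, the derivative $\partial\varphi$ is a form of degree $k-j$ on the fibres of $T_X$, with values in $\cL$. Let $B_j$ be the common zero set of these derivatives in the geometric generic fibre $\PP^{n-1}$ of $p$. By Euler's identity, $B_j$ consists of the points of that fibre where $\varphi$ has multiplicity greater than $j$.

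\medskip
\noindent\textbf{Case 1: $B_{(n-1)h}$ is not empty.}
The dimensions of the $n$ sets
\[
B_0\supset B_h\supset\dots\supset B_{(n-1)h}
\]
lie between $0$ and $n-2$. So $\dim B_j=\dim B_{j+h}$ for some $j\le(n-2)h$. Write this dimension as $n-1-r$, with $1\le r\le n-1$. Let $Z$ be the union of the components of $B_{j+h}$ of this dimension; it is defined over $\mathbb C(X)$.

The Chow form of $Z$ spans a line in the generic fibre of a tensor bundle $\cT_1$. Saturating this line gives a divisor $G$ and a section
\[
\mathrm{Ch}\in H^0(X,\cT_1\otimes\cO_X(G))
\]
that does not vanish along any divisor. By Lemma \ref{Lem tensor}(1), $G$ is pseudo-effective. If $G\equiv0$, then Lemma \ref{Lem tensor}(2) makes a general fibre of $Z$ invariant under $SU(n)$. This is impossible, as $SU(n)$ is transitive on $\PP^{n-1}$. So $G\not\equiv0$.

Consider
\[
\mathcal R=\Res(\partial_1\varphi,\dots,\partial_r\varphi,\ell_1,\dots,\ell_{n-r})
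\]
as a polynomial in $\partial_i\in\Sym^jT_X$ and $\ell_i\in\Omega_X$. It is a section of a tensor bundle twisted by $\cL^a$, where $a=r(k-j)^{r-1}$.

Since $B_j$ has codimension $r$, any $r$ general derivatives of order $j$ meet properly in the geometric generic fibre. Each has multiplicity at least $h$ along $Z$, so their intersection cycle contains $h^rZ$. By (a), $\mathcal R$ is nonzero and is divisible by $\mathrm{Ch}^{h^r}$ over $\mathbb C(X)$. By Gauss's lemma the quotient is regular on $X$. It is a nonzero section of a tensor bundle twisted by $\cL^a(-h^rG)$. Lemma \ref{Lem tensor}(1) now gives
\[
G\preceq\frac{a\,tk}{h^r}H\preceq rt(4n^2)^rH .
\]

\medskip
\noindent\textbf{Case 2: $B_{(n-1)h}$ is empty.}
Then $\Sigma$ does not dominate $X$, so $p(\Sigma)$ contains a prime divisor $G$. Put $j=(n-1)h$. As a polynomial in $\partial_i\in\Sym^jT_X$,
\[
\mathcal R=\Res(\partial_1\varphi,\dots,\partial_n\varphi)
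\]
is a nonzero section of a tensor bundle twisted by $\cL^a$, where $a=n(k-j)^{n-1}$. Every derivative of order $j$ has multiplicity at least $h$ on $\PP$ along $\Sigma$. Applying (b) to an arc transverse to $G$ at a general point, we see that $\mathcal R$ vanishes to order at least $h^n$ along $G$. By Lemma \ref{Lem tensor}(1), $G\preceq nt(4n^2)^nH$.
\end{proof}

\subsection{The estimate}

\begin{Thm}\label{Thm c2}
Let $X$ be a Calabi--Yau $n$-fold and $H$ a normalized ample class. If
\[
c_2(X)\cdot H^{n-2}>50n(n+1),
\]
then there is an integral class $G\not\equiv0$ with $0\preceq G\preceq5n(4n^2)^nH$.
\end{Thm}

\begin{proof}
Suppose that there is no such class. By Lemma \ref{Lem G}, $p(\Sigma)$ has codimension at least two. A general surface $S$ cut out by divisors proportional to $H$ meets $p(\Sigma)$ in a finite set. By Lemma \ref{Lem curve}, $\Omega_X\langle2tH\rangle|_S$ is nef, so its Segre number $c_1^2-c_2$ is nonnegative. This reads
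\[
c_2(X)\cdot H^{n-2}\le\Bigl(n^2-\binom n2\Bigr)(2t)^2\le50n(n+1).\qedhere
\]
\end{proof}

In Picard number two we can replace $G$ by a class of bounded norm.

\begin{Cor}\label{Cor c2}
There is a constant $C_n$ with the following property. In the situation of Theorem \ref{Thm c2}, if $\rho(X)=2$, then some nonzero integral class $x$ satisfies $|x|_H\le C_n$.
\end{Cor}

\begin{proof}
Put $C=5n(4n^2)^n$ and write $G=aH+b\alpha$, choosing the sign of $\alpha$ so that $b\ge0$. We have $0<a\le C$. If $b\le2C$, take $x=G$.

Suppose that $b>2C$. The pseudo-effective class $CH-G$ is then a positive multiple of $H-s_0\alpha$ with $s_0>2$. So there is a big rational class proportional to $H-s_1\alpha$ with $s_1>2$. Some prime component $E$ of an effective representative is proportional to $H-s\alpha$ with $s>2$.

Put $\beta=H-\alpha/s$. It is a positive combination of $H$ and $E$, and $q(\beta,E)=0$. Hence $q(\beta,\cdot)$ is nonnegative on every prime divisor, and so on every pseudo-effective class.

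The classes $G$ and $E$ are pseudo-effective and not proportional, so $G+E$ is big. Let $x$ be the moving part of $|m(G+E)|$, with $m$ as in Theorem \ref{Thm Birkar}(1). Then $x\ne0$ and $q(x,x)\ge0$. Thus $x=uH+w\alpha$ with $|w|\le u$, and
\[
u/2\le u+w/s=q(\beta,x)\le m\,q(\beta,G)\le mC .
\]
It follows that $|x|_H\le 2\sqrt2\,mC$.
\end{proof}

\section{Boundedness from a basis of bounded norm}

The aim of this section is Theorem \ref{Thm interior}, which handles ample classes away from the roots of the cup form.

\subsection{The width of the pseudo-effective cone}

\begin{Lem}\label{Lem width}
Let $X$ be a smooth $n$-fold with $\rho(X)=2$, and let $H$ be a normalized ample class. Define $c>0$ by $n(n-1)2^{n-2}c^2=1$. Then at least one of the classes $H\pm c\alpha$ is pseudo-effective.
\end{Lem}

\begin{proof}
Suppose not. Choose the sign of $\alpha$ so that the pseudo-effective cone is spanned by $H+s_+\alpha$ and $H-s_-\alpha$ with $s_+\le s_-<c$. As $c<1$, the form $q$ is positive on any two nonzero pseudo-effective classes.

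Let $L$ be very ample and proportional to $H$, and put $d=L^n$. Take $0<s<s_+$ such that $\beta=sd^{1/n}\alpha$ is rational, and represent $\beta$ by a $\Q$-divisor. The class $L-\beta$ is big, so it is represented by an effective $\Q$-divisor $\sum a_iE_i$. Let
\[
X=Y_n\supset Y_{n-1}\supset\dots\supset Y_2=S
\]
be successive general sections by $|L|$. By Bertini's theorem each $E_i\cap S$ is irreducible, and $L-\beta$ has positive degree on it. Hence $(L-\beta)|_S$ is nef.

For $m$ large and divisible, and $j\in\Z$, set
\[
f_i(j)=h^0(Y_i,m\beta+jL)-h^1(Y_i,m\beta+jL).
\]
We have $f_i(j)=0$ for $j\ll0$, and the restriction sequence gives $f_i(j)-f_i(j-1)\ge f_{i-1}(j)$ for $i\ge3$. Summing $n-2$ times, we obtain
\begin{equation}\label{eq sum}
h^0(X,m(L+\beta))\ge f_n(m)\ge\sum_{j\le m}\binom{m-j+n-3}{n-3}f_2(j).
\end{equation}

If $j<-m$, then $-(m\beta+jL)|_S$ is ample, so $f_2(j)=0$ by Kodaira vanishing. If $|j|\le m$, then Riemann--Roch gives
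\[
\chi(S,m\beta+jL)=\tfrac d2(j^2-s^2m^2)+O(m).
\]
Filtering sections along a smooth curve in $\bigl|L|_S\bigr|$ gives
\[
h^2(S,m\beta+jL)=h^0(S,K_S-m\beta-jL)\le\tfrac d2\min(j,0)^2+O(m).
\]
Both error terms are uniform in $j$. Therefore
\[
f_2(j)\ge\tfrac d2\bigl(\max(j,0)^2-s^2m^2\bigr)-O(m)\qquad(|j|\le m).
\]
Insert this in \eqref{eq sum} and let $m\to\infty$. We find
\[
\vol(H+s\alpha)\ge1-n(n-1)2^{n-3}s^2\ge\tfrac12 .
\]
This is absurd, since the volume tends to zero as $s\to s_+$.
\end{proof}

\subsection{A nef and big class of bounded volume}

\begin{Thm}\label{Thm interior}
Fix $n$ and $R>0$. Consider the Calabi--Yau $n$-folds with $\rho=2$ that have a normalized ample class $H$ and two independent integral classes of norm $|\cdot|_H\le R$. They form a bounded family.
\end{Thm}

\begin{proof}
The letter $C$ denotes positive constants depending only on $n$ and $R$. By Theorem \ref{Thm Birkar}(2), it suffices to find a nef and big integral class on $X$ of volume at most $C$.

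\medskip
\noindent\textbf{Step 1: a bounded birational model.}
By Lemma \ref{Lem width}, we may assume that the open cone spanned by $H$ and $H+c\alpha$ consists of big classes. Every closed disc of radius $R$ contains an integral class. So there is a big integral class $D$ with $\deg D\le C$.

Let $N$ be a general member of the moving part of $|mD|$, with $m$ as in Theorem \ref{Thm Birkar}(1). It is a prime divisor with $\vol(N)\ge1$ and $\deg N\le C$. Lemma \ref{Lem vol} gives $\vol(N+H)\le C$, and then $N\preceq CH$ and $H\preceq CN$.

Run a $(K_X+\varepsilon N)$-MMP with scaling for small $\varepsilon>0$ \cite{BCHM10}. As $N$ is moving, no divisor is contracted. We obtain a small crepant map $X\dashrightarrow X'$, where $X'$ is $\Q$-factorial with canonical singularities and the transform $N'$ is nef. We identify divisor classes on $X$ and $X'$; this preserves volumes and the order $\preceq$.

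By Theorem \ref{Thm Birkar}(2), there is a very ample $A$ on $X'$ with $A^n\le C$ and $A^{n-1}\cdot N'\le C$. Lemma \ref{Lem vol} on $X'$ gives $A\preceq CN$ and $N\preceq CA$. Hence
\begin{equation}\label{eq compare}
H\preceq CA,\qquad A\preceq CH .
\end{equation}

\medskip
\noindent\textbf{Step 2: there are independent integral classes $e_1,e_2$ with $0\preceq e_i\preceq CH$.}
The polarized varieties $(X',A)$ are bounded. So they have resolutions $Y$ which occur, together with the pullback $A_Y$ of $A$, in finitely many smooth projective families. We have $h^{2,0}(Y)=0$.

On the geometric generic fibre of such a family, choose very ample divisors $B_i$ spanning $H^2$. After a generically finite base change they spread out to very ample divisors spanning $H^2$ of all fibres over an open set. By Noetherian induction, every $N^1(Y)$ is spanned by very ample divisors $B_i$ with $A_Y^{n-1}\cdot B_i\le C$. Siu's criterion gives $B_i\preceq CA_Y$. The pushforwards of the $B_i$ span $N^1(X')$, and by \eqref{eq compare} two of them can serve as $e_1,e_2$.

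\medskip
\noindent\textbf{Step 3: there is $\tau=\tau(n,R)>0$ such that $(X,\tau\Delta)$ is klt for every effective $\Delta\preceq2H$.}
Adding an effective divisor, we may assume that $\Delta\equiv3H$. Let $\Delta'$ be its transform on $X'$. By \eqref{eq compare} and Theorem \ref{Thm Birkar}(3), $(X',\tau\Delta')$ is klt for a suitable $\tau$. On a common resolution, $K_X$ and $K_{X'}$ have the same pullback. Since $\Delta$ is nef, the negativity lemma shows that the pullback of $\Delta$ is at most that of $\Delta'$. So $(X,\tau\Delta)$ is klt.

\medskip
\noindent\textbf{Step 4: conclusion.}
Define a norm on $N^1(X)$ by
\[
\|x\|=\inf\{s\ge0:-sH\preceq x\preceq sH\},
\]
and let $\|\cdot\|^*$ be the dual norm on curve classes. Then $\vol(x)\le\|x\|^n$ and $\|e_i\|\le C$. All classes in the ball $\|x-H\|\le1/2$ are big.

Suppose that they are all nef. Choose $L\in\Z e_1+\Z e_2$ with $\|L-2CH\|\le C$. Then $L$ is nef and big of bounded volume.

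Otherwise the ball contains a class $H_0$ on the boundary of the nef cone. It vanishes on an extremal ray $\R_{\ge0}\gamma$ of the cone of curves. Choose $y$ with $\|y\|=1/4$ and $y\cdot\gamma=-\|\gamma\|^*/4$. Then $H/4\preceq H_0+y\preceq2H$, so $H_0+y$ is the class of an effective $\R$-divisor $\Delta$ as in Step 3.

The ray is $(K_X+\tau\Delta)$-negative. By \cite{Kaw91} it is spanned by a curve $\Gamma$ with $-\tau\Delta\cdot\Gamma\le2n$, that is, $\|\Gamma\|^*\le8n/\tau$. The integral class
\[
L=(e_1\cdot\Gamma)\,e_2-(e_2\cdot\Gamma)\,e_1
\]
is nonzero, has bounded norm $\|L\|$, and vanishes on $\Gamma$. So one of $\pm L$ is a positive multiple of the nef and big class $H_0$.
\end{proof}

\section{Arithmetic of the cup form}

This section supplies the two arithmetic inputs, Proposition \ref{Prop Roth} and Proposition \ref{Prop div}. The lattice $\Lambda$ has rank two, and the forms $F$ and $P$ are fixed.

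\subsection{Ample classes near an irrational root}

\begin{Prop}\label{Prop Roth}
Let $X_i$ be Calabi--Yau $n$-folds of type $(F,P)$, with normalized ample classes $H_i$. Suppose that the rays of the $H_i$ converge to an irrational root of $F$ of multiplicity $k<n/2$.

(1) The minimum of $|x|_{H_i}$ over $0\ne x\in\Lambda$ tends to infinity.

(2) If $P$ has multiplicity less than $k$ at this root, then $P(H_i)$ tends to infinity.
\end{Prop}

\begin{proof}
Choose linear coordinates $(u,w)$ on $\Lambda_\R$, with real algebraic coefficients, so that the limit ray is spanned by $(1,0)$. Then $F=w^kF_1$ with $F_1(1,0)\ne0$. Dropping the index $i$, write $H=s^{-1}(1,\varepsilon)$. We have $\varepsilon\to0$, and $F(H)=1$ gives $s\asymp|\varepsilon|^{k/n}$.

(1) The Hessian of $-\log|F|$ at $H$ takes the value $na^2+n(n-1)b^2$ on $aH+b\alpha$. So it is comparable to $|\cdot|_H^2$. By homogeneity it is $s^2$ times the Hessian at $(1,\varepsilon)$, whose value on $x=(u,w)$ is
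\[
k\,w^2/\varepsilon^2+(n-k)u^2+O\bigl(|\varepsilon|u^2+|uw|+w^2\bigr).
\]
Hence, for small $\varepsilon$,
\[
|x|_H\asymp|\varepsilon|^{k/n}\,T,\qquad T=\max\bigl(|u|,|w/\varepsilon|\bigr).
\]
Fix $\eta>0$ with $k/n<1/(2+\eta)$. By Roth's theorem \cite[Part D]{HS00}, there is $c_\eta>0$ such that all nonzero $x\in\Lambda$ satisfy
\[
|w|\ge c_\eta\max(|u|,|w|)^{-1-\eta}.
\]
So $|\varepsilon|T\ge c_\eta T^{-1-\eta}$. Thus $|x|_H$ is at least a constant times $|\varepsilon|^{k/n-1/(2+\eta)}$, which tends to infinity.

(2) We have $P(H)>0$, and $P(H)=s^{2-n}P(1,\varepsilon)$ is at least a constant times
\[
|\varepsilon|^{k-1-k(n-2)/n}=|\varepsilon|^{2k/n-1}.\qedhere
\]
\end{proof}

\subsection{Divisorial contractions}

\begin{Prop}\label{Prop div}
Let $X$ be a Calabi--Yau $n$-fold with cup form $F$. Let $\pi\colon X\to X_0$ be a birational morphism onto a normal variety that contracts a prime divisor $E$. Let $L\in\Lambda$ be the primitive nef and big class vanishing on the contracted curves. Then $L^n$ is bounded in terms of $F$.
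\end{Prop}

\begin{proof}
Since $\rho(X)=2$, the divisor $-E$ is $\pi$-ample. Let $W$ be a component of a general fibre of the normalization of $E$ over $\pi(E)$. By adjunction, a general complete intersection curve $\Gamma_0\subset W$ satisfies $-K_W\cdot\Gamma_0\ge-E\cdot\Gamma_0>0$. Apply bend and break \cite[Theorem 5]{MM86} to the nef class $-E|_W$. It gives a contracted curve $\Gamma$ with
\[
0<-E\cdot\Gamma\le2\dim W\cdot\frac{-E\cdot\Gamma_0}{-K_W\cdot\Gamma_0}\le2n .
\]
As a functional on $\Lambda$, the curve $\Gamma$ is an integral multiple of $\det(L,\cdot)$. So $0<|\det(L,E)|\le2n$.

The differential $dF_L$ vanishes on $E$, because $L^{n-1}\cdot E=0$. Hence
\[
\frac{dF_L}{F(L)}=n\,\frac{\det(\cdot,E)}{\det(L,E)},
\]
and the denominator of this covector divides $(2n)!$.

Let $F_0$ be the product of the distinct nonconstant irreducible factors of $F$ over $\Z$. In a basis of $\Lambda$ we have $dF/F=(U_1,U_2)/F_0$, where the integral forms $F_0,U_1,U_2$ have no common root. As $L$ is primitive, the greatest common divisor of their values at $L$ divides a fixed nonzero integer. Therefore the nonzero integer $F_0(L)$ is bounded. So is $F(L)$, which divides a fixed multiple of $F_0(L)^n$.
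\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{Thm main}]
We begin with (2). If it fails, there is a sequence $X_i$ of type $(F,P)$ whose least very ample degrees tend to infinity. No subsequence is then bounded. Choose normalized ample classes $H_i$, and pass to a subsequence so that their rays converge.

If $F$ is positive on the limit ray, then the $H_i$ converge in $\Lambda_\R$. A fixed basis of $\Lambda$ then has bounded norms $|\cdot|_{H_i}$, which contradicts Theorem \ref{Thm interior}.

So the limit is a real root of $F$. It is irrational, and its conjugates are roots of the same multiplicity $k$. Hence $k\le n/2$. If $k<n/2$, the two parts of Proposition \ref{Prop Roth} together contradict Corollary \ref{Cor c2}.

If $k=n/2$, then $F$ is a multiple of a power of an irreducible indefinite quadratic form. By Pell's equation, $\operatorname{Aut}(\Lambda,F)$ acts cocompactly on $\{F=1\}$. So for each $i$ there is a basis of $\Lambda$ of uniformly bounded norms $|\cdot|_{H_i}$. This again contradicts Theorem \ref{Thm interior}.

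For (1), we may assume that the type occurs, so that $P\neq0$. An irreducible $F$ has no rational root. It has no root in common with $P$, since $\deg P<\deg F$. So (2) applies.

Part (3) follows from Proposition \ref{Prop div} and Theorem \ref{Thm Birkar}(2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor main}]
We treat the two orientations of $M$ separately. Let $X$ be a K\"ahler structure on $M$ inducing the given orientation, with $K_X$ nef. From $b_2=2$ we get $h^{2,0}(X)=0$. So $X$ is projective, and $\Lambda=H^2(M,\Z)/\mathrm{torsion}$ consists of divisor classes.

First suppose that $K_X\not\equiv0$. By Riemann--Roch,
\[
\chi(\cO_X)=R(c_1(X)),\qquad R(x)=\int_Me^{x/2}\hat A(M).
\]
The integer $|\chi(\cO_X)|$ is at most the sum of the Betti numbers of $M$. The leading form of $R$ is a nonzero multiple of $F$. So each curve $R=\chi$ is irreducible over $\Q$ and has $n\ge3$ distinct points at infinity.

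Such a curve has finitely many integral points. If it is geometrically irreducible, this is Siegel's theorem \cite[Part D]{HS00}. If it is not, its rational points lie in the intersection of two conjugate components. Hence $c_1(X)$ takes finitely many values in $\Lambda$. Moreover $K_X^n=F(K_X)\ne0$, so $K_X$ is nef and big of bounded volume. Minimal models of general type of fixed dimension and bounded volume form a bounded family \cite{MST20}.

Now suppose that $K_X\equiv0$. A finite \'etale cover of $X$ is a product of a torus, simply connected Calabi--Yau manifolds and irreducible symplectic manifolds \cite{Bea83}. Up to a constant, $F$ is the product of the rational forms obtained from the factors. So there is only one factor of positive dimension. It is not symplectic, as the Fujiki relation would make $F$ a multiple of a power of a quadratic form.

If the factor is a torus, then every nef and big class on $X$ is ample. The boundary rays of the ample cone are then roots of $F$, which leaves finitely many possible ample cones in $\Lambda_\R$. Choosing an integral class in each of them, we get boundedness from Theorem \ref{Thm Birkar}(2).

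In the remaining case $X$ is a Calabi--Yau $n$-fold whose type is determined by $M$, and Theorem \ref{Thm main}(1) applies. Finally, a bounded family of smooth projective varieties contains only finitely many deformation types.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Bea83]{Bea83} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983).

\bibitem[Bir21]{Bir21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[Bir23]{Bir23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023).

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[CP19]{CP19} F. Campana and M. P\u{a}un, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019).

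\bibitem[CPe11]{CPe11} F. Campana and T. Peternell, \emph{Geometric stability of the cotangent bundle and the universal cover of a projective manifold}, Bull. Soc. Math. France \textbf{139} (2011).

\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[Fal91]{Fal91} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991).

\bibitem[Fle84]{Fle84} H. Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. \textbf{59} (1984).

\bibitem[GKZ94]{GKZ94} I. Gelfand, M. Kapranov and A. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[HS00]{HS00} M. Hindry and J. Silverman, \emph{Diophantine geometry: an introduction}, Springer, 2000.

\bibitem[Huy03]{Huy03} D. Huybrechts, \emph{Finiteness results for compact hyperk\"ahler manifolds}, J. Reine Angew. Math. \textbf{558} (2003).

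\bibitem[Kaw91]{Kaw91} Y. Kawamata, \emph{On the length of an extremal rational curve}, Invent. Math. \textbf{105} (1991).

\bibitem[Kol91]{Kol91} J. Koll\'ar, \emph{Flips, flops, minimal models, etc.}, Surveys in Differential Geometry \textbf{1} (1991).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem[Li26a]{Li26a} M.-L. Li, \emph{Boundedness of Calabi--Yau threefolds I: Reducible cup cubic cases}, arXiv:2612.42527.

\bibitem[Li26b]{Li26b} M.-L. Li, \emph{Boundedness of Calabi--Yau threefolds II: Geometrically irreducible cup cubics}, arXiv:2612.44207.

\bibitem[MST20]{MST20} D. Martinelli, S. Schreieder and L. Tasin, \emph{On the number and boundedness of log minimal models of general type}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[MM86]{MM86} Y. Miyaoka and S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. \textbf{124} (1986).

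\bibitem[Mum66]{Mum66} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton University Press, 1966.

\bibitem[ST16]{ST16} S. Schreieder and L. Tasin, \emph{Algebraic structures with unbounded Chern numbers}, J. Topol. \textbf{9} (2016).

\bibitem[Wil89]{Wil89} P. M. H. Wilson, \emph{Calabi--Yau manifolds with large Picard number}, Invent. Math. \textbf{98} (1989).

\bibitem[Wil21]{Wil21} P. M. H. Wilson, \emph{Boundedness questions for Calabi--Yau threefolds}, J. Algebraic Geom. \textbf{30} (2021).

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\end{thebibliography}

\end{document}
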